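\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\sumst}{\sideset{}{^*}\sum}

\title[Bombieri--Vinogradov in almost all short intervals]
{A Bombieri--Vinogradov theorem for almost all short intervals and
applications to elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the primes in almost all intervals of length
$h\geq x^{2/15+\eps}$ near $x$ are equidistributed in arithmetic progressions,
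on average over the moduli up to $h^{1/2}(\log x)^{-B}$ and for any choice of
one reduced class per modulus. This is the range given by the Generalized
Riemann Hypothesis. As an application, almost all groups
$\Z/m\Z\times\Z/mk\Z$ with $m\leq M$ and $k\leq K$ are groups of points of
elliptic curves over prime fields when $M\leq K^{1/2+o(1)}$. This case of a
conjecture of Banks, Pappalardi and Shparlinski was known for
$M\leq K^{13/34-\eps}$.
\end{abstract}

\maketitle

\section{Introduction}

The Bombieri--Vinogradov theorem replaces the Generalized Riemann Hypothesis
(GRH) in problems which involve an average over the moduli. Its analogues for
short intervals have been studied since the work of Jutila, Motohashi, Huxley
and Iwaniec \cite{HI}, and Perelli, Pintz and Salerno \cite{PPS}. In several
applications one may also average over the position of the interval. For almost
all intervals of length $h$ near $x$, GRH allows moduli nearly as large as
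$h^{1/2}$, and it is natural to ask for an unconditional theorem of the same
strength. Koukoulopoulos \cite{Kou} studied this question by means of zero
density estimates and sieve methods. His ranges fall short of $h^{1/2}$ by a
power of $x$, and the zero density approach closes the gap only under the
density hypothesis.

One motivation comes from elliptic curves. Banks, Pappalardi and Shparlinski
\cite{BPS} conjectured that almost all groups $\Z/m\Z\times\Z/mk\Z$ with
$m\leq M$ and $k\leq K$ occur as groups of points over prime fields, unless $K$
is very small in terms of $M$. Chandee, David, Koukoulopoulos and Smith
\cite{CDKS} proved this for $M\leq K^{1/4-\eps}$, and the exponent was raised to
$13/34$ in \cite{Kou}. Under GRH the same argument reaches the exponent $1/2$.

In Section \ref{sec:ls} we prove a large sieve inequality for two characters
which vary independently to a common modulus. It rests on a count of close
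rational points in the plane. In Section \ref{sec:bv} we deduce the
Bombieri--Vinogradov theorem for almost all short intervals in the full GRH
range, for residue classes which depend arbitrarily on the modulus but not on the
interval (Theorem \ref{th:bv}). In Section \ref{sec:ec} we prove the conjecture
of Banks, Pappalardi and Shparlinski for $M\leq K^{1/2+o(1)}$. More precisely,
the missing groups have proportion $O(\delta)$ when $M\leq K^{1/2+\delta}$
(Theorem \ref{th:ec}). This requires moduli beyond the GRH range, which we reach
by a comparison with random matrices.

\section{A large sieve for pairs of characters}\label{sec:ls}

\subsection{Notation and conventions}
We write $n\sim N$ for $N<n\leq 2N$, and $\e(z)=\exp(2\pi iz)$. A star restricts
a sum to primitive characters, $\tau$ is the divisor function, and $*$ is
Dirichlet convolution. The letter $p$ denotes a prime. The $\ell^2$ norm of a
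sequence is $\|\cdot\|_2$ and the operator norm of a matrix is $\|\cdot\|$.
Implied constants are absolute in this section. Later they may depend on the
fixed parameters $A,C,\eps,\delta$, unless we say otherwise.

\subsection{Setting of the problem}
Let $1\leq M\leq N$ and $Q,T\geq1$, and suppose that
\[
 H:=MN/T\geq 1 .
\]
Given complex sequences $(\alpha_m)_{m\sim M}$ and $(\beta_n)_{n\sim N}$, put
$D_\alpha(\chi,t)=\sum_m\alpha_m\chi(m)m^{it}$, define $D_\beta$ likewise, and
set
\[
 \Sigma(Q,T)=\sum_{q\sim Q}\int_{-T}^{T}\
 \sumst_{\chi\bmod q}|D_\alpha(\chi,t)|^2
 \sumst_{\chi'\bmod q}|D_\beta(\chi',t)|^2\,dt .
\]
By orthogonality the sum over $\chi$ is $O((Q+M)\|\alpha\|_2^2)$. What remains is
$O((Q^2T+N)\|\beta\|_2^2)$ by Gallagher's hybrid large sieve \cite{Gal}. Hence
\begin{equation}\label{eq:classic}
 \Sigma(Q,T)\ll T\,(Q^3+Q^2M+QH/M+H)\,\|\alpha\|_2^2\|\beta\|_2^2 .
\end{equation}
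For our purpose the bracket has to be a little smaller than $QH$. The term $Q^2M$
prevents this when $M\geq H/Q$, and our aim is to replace it by $Q^2H^{1/2}$.

We conjugate $D_\beta$, so that the integral over $t$ localizes the ratio $n/m$
instead of the product $mn$. The terms $\chi=\chi'$ then resemble Young's large
sieve for rationals \cite{You}, but we need all pairs $(\chi,\chi')$. The related
idea of reading $mn'-m'n$ as the determinant of two nearly parallel lattice
vectors, and of bounding the resulting operator through its moments, appears in
\cite{OAI}. We use no result from these two papers.

\subsection{Lattice points in narrow sectors}
Let $\omega=H/M^2$. For $m\sim M$ and $n\sim N$ the slope $n/m$ lies between
$T\omega/2$ and $2T\omega$. For integers $0\leq j\leq 2T$, real $z$ and
$0<\lambda\leq 1/(2T)$, define
\begin{align*}
 S_j&=\{(m,n):\ m\sim M,\ n\sim N,\ j\omega\leq n/m<(j+2)\omega\},\\
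 W(z)&=\{(m,n):\ m\sim M,\ n\sim N,\ z<\log(n/m)\leq z+\lambda\}.
\end{align*}
Two slopes in $W(z)$ differ by less than $2T\omega\lambda\leq\omega$, so each
$W(z)$ is contained in some $S_j$. On $S_j$ the function $\log(n/m)$ varies by at
most $4/T$. Suppose that $G(z)$ vanishes when $W(z)$ is empty, and that
$|G(z)|\leq G_j$ when $W(z)\subset S_j$. It follows that
\begin{equation}\label{eq:windows}
 \int_\R|G(z)|\,dz\leq\frac5T\sum_jG_j .
\end{equation}

The next lemma says that most of the sectors become boxes with nearly equal sides
in a suitable basis.

\begin{lemma}\label{lem:sector}
There are $g_j\in\mathrm{SL}_2(\Z)$ and real numbers $L_j\geq(8H)^{1/2}$ such that
\[
 g_j^{-1}S_j\subset[-4L_j,4L_j]\times[-16H/L_j,16H/L_j]
\]
and
\begin{equation}\label{eq:skew}
 \#\{j:\ L_j\geq L\}\ll TH/L^2\qquad\text{for all }L>4H/M .
\end{equation}
In particular $\#S_j\ll H+L_j$.
\end{lemma}

\begin{proof}
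The set $S_j$ lies in the parallelogram
\[
 \mathcal K=\{(m,n)\in\R^2:\ |m|\leq 2M,\ |n-j\omega m|\leq 4H/M\},
\]
which has area $32H$. Let $L_j$ be the largest real number such that
$L_je_1\in\mathcal K$ for some nonzero $e_1\in\Z^2$. Then $e_1$ is primitive, and
$L_j^2\geq8H$ by Minkowski's theorem. Complete $e_1$ to a matrix
$g_j=(e_1,e_2)\in\mathrm{SL}_2(\Z)$ and write $v=u_1e_1+u_2e_2$ for
$v\in\mathcal K$. The convex hull of $\pm v$ and $\pm L_je_1$ has area
$2L_j|u_2|$, so $|u_2|\leq16H/L_j\leq2L_j$.

Let $v^*\in\mathcal K$ have the largest second coordinate $u_2^*$. Adding a
multiple of $e_1$ to $e_2$, we may assume that $|u_1^*|\leq u_2^*$. The vector
$v-(u_2/u_2^*)v^*$ is a real multiple of $e_1$ and lies in $2\mathcal K$.
Therefore $|u_1|\leq2L_j+|u_2|\leq4L_j$.

Now let $L_j\geq L>4H/M$ and $e_1=(c,d)$. We have
\[
 |c|\leq2M/L,\qquad |d-j\omega c|\leq4H/(ML)<1 .
\]
Thus $c\neq0$, and we may take $c\geq1$. For each $c$ there are $O(cN/M)$ possible
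values of $d$. Each pair $(c,d)$ confines $j$ to an interval of length
$8M/(Lc)\geq4$. Summing over $c\leq2M/L$ gives $O(MN/L^2)$ values of $j$.
\end{proof}

\subsection{Large sieve inequality for pairs of characters}
We first need a large sieve for rational points with a common denominator.
Inequalities of this kind were studied by Zhao \cite{Zhao}. We prove a version
which keeps track of the shape of the box.

\begin{lemma}\label{lem:plane}
Let $R_1\geq R_2\geq1$, and let $(\gamma_u)$ be supported on the $u\in\Z^2$ with
$|u_1|\leq R_1$ and $|u_2|\leq R_2$. Then
\[
 \sum_{q\sim Q}\ \sum_{\substack{a_1,a_2\bmod q\\ \gcd(a_1,a_2,q)=1}}
 \Big|\sum_u\gamma_u\,\e\Big(\frac{a_1u_1+a_2u_2}{q}\Big)\Big|^2
 \ll(Q^3+Q^2R_1+R_1R_2)\|\gamma\|_2^2 .
\]
\end{lemma}

\begin{proof}
The points $(a_1/q,a_2/q)$ are distinct in $(\R/\Z)^2$. Call two of them close if,
for both $i=1,2$, their $i$-th coordinates are within $1/(2R_i)$ modulo $1$. By
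the multidimensional large sieve (\cite{Hux}, see also \cite[Theorem 2]{Zhao}), a
set of points of which no two are close contributes $O(R_1R_2\|\gamma\|_2^2)$. If
every point is close to at most $\nu$ points, itself included, then a greedy
colouring divides the points into $\nu$ such sets. So it suffices to show, for any
real $\theta_1,\theta_2$, that there are
\begin{equation}\label{eq:close}
 \ll1+Q^2/R_2+Q^3/(R_1R_2)
\end{equation}
primitive triples $(q,a_1,a_2)$ with $q\sim Q$ and $|a_i/q-\theta_i|\leq1/R_i$.

The pairs $(q,a_1)$ which occur lie in a triangle of area $4Q^2/R_1$ with a vertex
at the origin. Suppose that they are not all on one line through the origin. Then
they span, with the origin, a lattice polygon of positive area, and by Pick's
theorem there are $O(Q^2/R_1)$ of them. Each allows $O(1+Q/R_2)$ values of $a_2$,
which gives \eqref{eq:close}.

Otherwise $(q,a_1)=k(s,b)$ with a fixed primitive vector $(s,b)$ and
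$1\leq k\leq2Q/s$. Since the triple is primitive, $\gcd(a_2,k)=1$. The fractions
$a_2/k$ are therefore distinct and at least $(s/2Q)^2$ apart. They lie in an
interval of length $2s/R_2$, so there are $O(1+Q^2/R_2)$ of them.
\end{proof}

\begin{theorem}\label{th:ls}
Suppose that $H\leq M^2$ and $|\alpha_m|,|\beta_n|\leq1$. Then
\[
 \Sigma(Q,T)\ll T\,(Q^3+Q^2H^{1/2}+H)\,MN\log(2N).
\]
\end{theorem}

\begin{proof}
Gauss sums and orthogonality give
\[
 \sumst_{\chi\bmod q}|D_\alpha(\chi,t)|^2\leq
 \sum_{\substack{a\bmod q\\ \gcd(a,q)=1}}\Big|\sum_m\alpha_mm^{it}\e(am/q)\Big|^2 .
\]
We treat $D_\beta$ in the same way and conjugate its inner sum. Put
$\gamma_{m,n}=\alpha_m\overline{\beta_n}$, and let $q,a_1,a_2$ run as in Lemma
\ref{lem:plane}. Then
\[
 \Sigma(Q,T)\leq\sum_{q,a_1,a_2}\int_{-T}^T
 \Big|\sum_{m,n}\gamma_{m,n}\Big(\frac nm\Big)^{-it}
 \e\Big(\frac{a_1m+a_2n}q\Big)\Big|^2dt .
\]
For finitely many real frequencies $\xi$, Plancherel's theorem gives
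\begin{equation}\label{eq:planch}
 \int_\R\Big|\sum_{z<\xi\leq z+\lambda}c_\xi\Big|^2dz
 =\frac1{2\pi}\int_\R\Big|\sum_\xi c_\xi e^{i\xi t}\Big|^2
 \Big(\frac{2\sin(\lambda t/2)}{t}\Big)^2dt .
\end{equation}
Taking $\lambda=1/(2T)$, as in Gallagher's lemma \cite{Gal}, we obtain
\[
 \Sigma(Q,T)\ll T^2\int_\R\sum_{q,a_1,a_2}
 \Big|\sum_{(m,n)\in W(z)}\gamma_{m,n}\,\e\Big(\frac{a_1m+a_2n}q\Big)\Big|^2dz .
\]
When $W(z)\subset S_j$ we substitute $(m,n)=g_ju$. The transpose of $g_j$ permutes
the admissible pairs $(a_1,a_2)$ modulo $q$. So Lemma \ref{lem:plane} applies with
$R_1=4L_j$ and $R_2=\max(1,16H/L_j)$, and \eqref{eq:windows} yields
\[
 \Sigma(Q,T)\ll T\sum_j(Q^3+Q^2L_j+H)(H+L_j).
\]
As $H/M\leq H^{1/2}$, a dyadic decomposition and \eqref{eq:skew} show that
$\sum_jL_j\ll TH^{1/2}$ and $\sum_jL_j^2\ll TH\log(2N)$. Since $TH=MN$, the proof
is complete.
\end{proof}

\section{A Bombieri--Vinogradov theorem in almost all short intervals}
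\label{sec:bv}

From now on $x$ is large, $\LL=\log x$ and $1\leq h\leq x$. We put
\begin{gather*}
 \psi(y,h;q,a)=\sum_{\substack{y<n\leq y+h\\ n\equiv a\bmod q}}\Lambda(n),\\
 E(q,a)=\Big(\frac1x\int_x^{2x}
 \Big|\psi(y,h;q,a)-\frac h{\ph(q)}\Big|^2dy\Big)^{1/2}.
\end{gather*}
Koukoulopoulos \cite{Kou} proved equidistribution on average over $y$ and
$q\leq Q$ for $Q^2\leq hx^{-1/6-\eps}$, with a smaller power of $x$ lost when
$h>x^{1/2}$. He also obtained the existence of primes for
$Q^2\leq hx^{-1/15-\eps}$. We remove the power of $x$.

\begin{theorem}\label{th:bv}
Let $A,\eps>0$ and $B=10A+65$. If $x^{2/15+\eps}\leq h\leq x$ and
$Q\leq h^{1/2}\LL^{-B}$, then
\[
 \sum_{q\leq Q}\ \max_{\gcd(a,q)=1}E(q,a)\ll h\LL^{-A}.
\]
\end{theorem}

\begin{remark}
For $h=x^{1/2}$ the moduli now go up to $x^{1/4-o(1)}$ instead of $x^{1/6-\eps}$.
In \cite{Kou} the maximum over $a$ is taken inside the integral, which our
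argument does not allow. The lower bound on $h$ is the one obtained by Guth and
Maynard \cite{GM} for the modulus $1$. We need it only for characters whose
conductor is at most a power of $\LL$.
\end{remark}

For an arithmetic function $f$ we use the seminorm
\[
 \NN(f)=\Big(\frac1x\int_x^{2x}\Big|\sum_{y<n\leq y+h}f(n)\Big|^2dy\Big)^{1/2}.
\]
The first two lemmas are standard. The first goes back to Saffari and Vaughan
\cite{SV}.

\begin{lemma}\label{lem:sv}
If $f$ has finite support, then
\begin{align}
 \NN(f)^2&\ll\frac xh\int_0^{2h/x}\int_\R
 \Big|\sum_{z<\log n\leq z+\lambda}f(n)\Big|^2dz\,d\lambda\label{eq:sv1}\\
 &\ll\int_\R\Big|\sum_nf(n)n^{it}\Big|^2
 \min\Big(\frac hx,\frac1{|t|}\Big)^2dt .\label{eq:sv2}
\end{align}
\end{lemma}

\begin{proof}
Let $F(y)=\sum_{n\leq y}f(n)$. We write $F(y+h)-F(y)$ as the difference of
$F(y+w)-F(y)$ and $F(y+w)-F(y+h)$, and average over $h\leq w\leq2h$. This gives
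\[
 \NN(f)^2\ll\frac1{xh}\int_x^{3x}\int_0^{2h}|F(y+w)-F(y)|^2\,dw\,dy .
\]
The substitution $y=e^z$, $y+w=e^{z+\lambda}$ gives \eqref{eq:sv1}, and
\eqref{eq:planch} gives \eqref{eq:sv2}.
\end{proof}

\begin{lemma}\label{lem:small}
Let $A,C,\eps>0$ and $h\geq x^{2/15+\eps}$. For every primitive character $\chi$
modulo $q\leq\LL^C$ we have $\NN(\Lambda\chi-\one_{q=1})\ll h\LL^{-A}$.
\end{lemma}

\begin{proof}
Let $T=x^{1+\eps/2}/h$, so that $T^{30/13}\leq x^{2-\eps}$. Let $\varrho$ run over
the nontrivial zeros of $L(s,\chi)$ with $|\Im\varrho|\leq T$. By the explicit
formula \cite[Chapter 5]{IK}, the sum over $(y,y+h]$ is
\[
 -\int_y^{y+h}\sum_\varrho u^{\varrho-1}\,du+O(hx^{-\eps/3}).
\]
We apply the Cauchy--Schwarz inequality and expand the square. There are $O(\LL)$
zeros in each unit range of ordinates, so
\[
 \NN(\Lambda\chi-\one_{q=1})^2\ll
 h^2\LL^2\sum_\varrho x^{2\Re\varrho-2}+h^2x^{-2\eps/3}.
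\]
Let $N(\sigma)$ count the zeros with $\Re\varrho\geq\sigma$. Chen, Gupta and Li
\cite[Theorem 1.2]{CGL}, extending \cite{GM}, proved for $1/2<\sigma<1$ that
\[
 N(\sigma)\leq(qT)^{o(1)}
 \big(q^{7(1-\sigma)/3}T^{2(1-\sigma)}+(qT)^{30(1-\sigma)/13}\big).
\]
With $N(0)\ll T\LL$, this shows that the zeros with $\Re\varrho\leq9/10$
contribute at most $x^{-\eps/10+o(1)}$ to the last sum. For $\sigma\geq9/10$ we
have
\[
 N(\sigma)\ll(qT)^{2(1-\sigma)/\sigma}\LL^{14}\ll x^{(2-\eps)(1-\sigma)}\LL^{14}
\]
by \cite[Theorem 12.1]{Mon}. The Vinogradov--Korobov region and Siegel's theorem
give $\Re\varrho\leq1-\LL^{-3/4}$. So the remaining zeros contribute
$O(\LL^{15}\exp(-\eps\LL^{1/4}))$.
\end{proof}

The large conductors are treated by Theorem \ref{th:ls}, without any information
on zeros.

\begin{lemma}\label{lem:large}
Let $A>0$, $C=10A+35$ and $\LL^C\leq Q\leq h^{1/2}\LL^{-C}$. For each $q\sim Q$
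let $f_q=\sum^*_{\chi\bmod q}c_\chi\chi$, where $|c_\chi|\leq1$. Then
\[
 \sum_{q\sim Q}\NN(\Lambda f_q)\ll Qh\LL^{-A}.
\]
\end{lemma}

\begin{proof}
On the integers larger than $U$, Vaughan's identity reads
\begin{equation}\label{eq:vaughan}
 \Lambda=\mu_{\leq U}*\log-(\mu_{\leq U}*\Lambda_{\leq U})*1
 +\Lambda_{>U}*(\mu_{>U}*1).
\end{equation}
Here the subscripts restrict the support. The function $\mu_{>U}*1$ vanishes on
$[1,U]$ and is bounded by $\min(U,\tau(n))$ in absolute value. We take
$U=\LL^{2A+7}$, so that $\LL^C=U^5$.

By the P\'olya--Vinogradov inequality and partial summation, the first two terms
of \eqref{eq:vaughan} contribute $O(U^2Q^{5/2}\LL^2)$. This is acceptable, because
$Q^{3/2}\leq h^{3/4}\leq h\LL^{-C}$.

On $(x,3x]$ the last term is a sum of $O(\LL)$ convolutions $\alpha*\beta$ of
sequences supported on $m\sim M$ and $n\sim N$. After exchanging the factors if
necessary, we have
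\begin{gather*}
 U\leq M\leq N,\qquad x/4\leq MN\leq3x,\\
 |\alpha_m|,|\beta_n|\leq U,\qquad\|\alpha\|_2^2\|\beta\|_2^2\ll x\LL^5 .
\end{gather*}
The Dirichlet polynomial of $(\alpha*\beta)f_q$ is
$\sum^*_\chi c_\chi D_\alpha(\chi,t)D_\beta(\chi,t)$. We insert it in
\eqref{eq:sv2} and apply the Cauchy--Schwarz inequality to the sum over $\chi$.
Put $T=x/h$, so that $H=MN/T\asymp h$, and cut $\R$ into intervals of length $2T$.
This gives
\[
 \sum_{q\sim Q}\NN((\alpha*\beta)f_q)^2\ll T^{-2}\sup_{t_0\in\R}\Sigma_{t_0}(Q,T),
\]
where $\Sigma_{t_0}$ is formed with the coefficients $\alpha_mm^{it_0}$ and
$\beta_nn^{it_0}$.

We use Theorem \ref{th:ls} if $M^2\geq H$, and \eqref{eq:classic} otherwise. In
our range $Q^3+Q^2h^{1/2}+h\leq3Qh\LL^{-C}$. In both cases the right side is
therefore
\[
 \ll Qh^2\LL^5(U^4\LL^{-C}+U^{-1})\ll Qh^2\LL^{-2A-2}.
\]
It remains to apply the Cauchy--Schwarz inequality in $q$ and to sum over the
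$O(\LL)$ convolutions.
\end{proof}

\subsection{Proof of Theorem \ref{th:bv}}
Let $f_{d,a}=\sum^*_{\chi\bmod d}\overline{\chi}(a)\chi$ and
\[
 R_d=\max_{\gcd(a,d)=1}\NN(\Lambda f_{d,a}-\one_{d=1}).
\]
The function $\ph(q)^{-1}\sum_{d\mid q}f_{d,a}(n)$ is bounded by $1$, and it equals
$\one_{n\equiv a\bmod q}$ when $n$ is coprime to $q$. The sum of $\Lambda(n)$ over
the other $n\leq3x$ is $O(\LL^2)$. Hence
\[
 \sum_{q\leq Q}\max_aE(q,a)\ll\sum_{q\leq Q}\frac1{\ph(q)}\sum_{d\mid q}R_d+Q\LL^2
 \ll\LL\sum_{d\leq Q}\frac{R_d}{\ph(d)}+Q\LL^2 .
\]
The terms with $d\leq\LL^B$ are acceptable by Lemma \ref{lem:small}. We divide the
others into $O(\LL)$ dyadic ranges, use $1/\ph(d)\ll\LL/d$, and apply Lemma
\ref{lem:large} with $A+3$ in place of $A$. \qed

\section{Groups of points on elliptic curves}\label{sec:ec}

Call a pair of positive integers $(m,k)$ \emph{missing} if no elliptic curve over
a prime finite field has group of points $\Z/m\Z\times\Z/mk\Z$. Let $R(M,K)$ be
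the number of missing pairs with $m\leq M$ and $k\leq K$. The conjecture of
\cite{BPS} predicts that $R(M,K)=o(MK)$ when $K\to\infty$ and
$K\geq(\log M)^{2+\eps}$. It was known for $M\leq K^{13/34-\eps}$ by \cite{Kou}.
For $M\leq K^{1/2}$, it was shown in \cite{CDKS} that a positive proportion of the
pairs are not missing.

\begin{theorem}\label{th:ec}
\textup{(i)} For every $A>0$ there is $B'>0$ such that, for large $K$,
\[
 R(M,K)\ll MK(\log K)^{-A}\qquad\text{if }1\leq M\leq K^{1/2}(\log K)^{-B'}.
\]
\textup{(ii)} There is an absolute constant $c$ such that, for every $\delta>0$
and $K\geq K_0(\delta)$,
\[
 R(M,K)\leq c\,\delta MK\qquad\text{if }1\leq M\leq K^{1/2+\delta}.
\]
In particular $R(M,K)=o(MK)$ when $K\to\infty$ and $M\leq K^{1/2+o(1)}$.
\end{theorem}

\begin{remark}
We do not prove the conjecture for $M=K^{1/2+\delta}$ with $\delta$ fixed. The loss
in (ii) comes from the integers $m$ which have no prime factor of a convenient
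size.
\end{remark}

We use the following consequence of R\"uck's theorem \cite{Ruck}, see
\cite{BPS,CDKS}. The pair $(m,k)$ is not missing if there is a prime $\ell$ with
\begin{equation}\label{eq:ruck}
 \ell\equiv1\bmod m,\qquad|\ell-1-km^2|<2m\sqrt k .
\end{equation}

\subsection{Removing a small prime from the modulus}
In part (ii) the moduli exceed the square root of the length of the interval. As
in Zhang's work \cite{Zhang}, we fix a large factor of the modulus and average
over a small one. In this subsection $M,N$ have the same meaning as in Section
\ref{sec:ls}. We put
\[
 \Delta_p(n)=\one_{n\equiv1\bmod p}-1/p,\qquad
 f_{p,s}(n)=\one_{n\equiv1\bmod s}\,\Delta_p(n).
\]

\begin{lemma}\label{lem:remove}
Let $\eps>0$, $x^{1/3}\leq h\leq x^{3/5}$ and $x^\eps\leq P\leq x^{10^{-5}}$. Let
$s$ be a positive integer such that $Y=h/s^2$ satisfies $P^{3/2}\leq Y\leq P^3$.
If $\PP$ is the set of primes $p\sim P$ not dividing $s$, then
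\[
 \sum_{p\in\PP}\NN(\Lambda f_{p,s})\ll\frac hs\,P^{-1/30}.
\]
\end{lemma}

\begin{proof}
\textbf{Reduction to sectors.} We use \eqref{eq:vaughan} with $U=sP^{1/4}$. Note
that $U^3\leq h^{3/2}\leq x$. Consider the sum of $f_{p,s}(dn)$ over $n$ in an
interval of length at most $h/d$. It is $O(1)$ if $p\nmid d$, and $O(1+h/(dps))$
if $p\mid d$. So the parts of the first two terms of \eqref{eq:vaughan} in which
the first variable $d$ is at most $U$ contribute
\[
 \ll\LL^2\Big(PU+\frac h{sP}\Big)\ll\LL^2\,\frac hs\,P^{-1/4}.
\]
In all remaining terms both variables exceed $U$. They form $O(\LL)$ convolutions
$\alpha*\beta$ with $U\leq M\leq N$ and $x/4\leq MN\leq3x$. The coefficients are at
most $x^{o(1)}$, and we normalize them to be bounded by $1$. By \eqref{eq:sv1} and
the Cauchy--Schwarz inequality, it suffices to prove for $0<\lambda\leq2h/x$ that
\begin{equation}\label{eq:V}
 V:=\sum_{p\in\PP}\int_\R
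 \Big|\sum_{z<\log k\leq z+\lambda}(\alpha*\beta)(k)f_{p,s}(k)\Big|^2dz
 \ll hYP^{-107/100}\LL .
\end{equation}
Indeed $hY=(h/s)^2$ and $7/200>1/30$.

Take $T=x/(4h)$ in Section \ref{sec:ls}, so that $h\leq H\leq12h$. Expanding the
square gives a sum over $k=mn'$ and $k'=m'n$ with weight
$\max(0,\lambda-|\log(k/k')|)$. This weight is also the measure of the set of $z$
for which $W(z)$ contains both $v=(m,n)$ and $v'=(m',n')$. With
$\gamma_v=\alpha_m\overline{\beta_n}$ we get $V=\int_\R G(z)\,dz$, where
\[
 G(z)=\sum_{\substack{v,v'\in W(z)\\ mn'\equiv m'n\equiv1\bmod s}}
 \gamma_v\overline{\gamma_{v'}}\sum_{p\in\PP}\Delta_p(mn')\Delta_p(m'n).
\]
The congruences say that $v\equiv(r_1,r_2)$ and
$v'\equiv(\overline{r_2},\overline{r_1})$ modulo $s$, for a pair of units
$r=(r_1,r_2)$. Here the bar denotes the inverse modulo $s$. We apply
\eqref{eq:windows} and distinguish two cases, according to the size of $L_j$
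relative to $L_*=Hs^{-1}P^{-1/5}$. Note that $L_*>4H/M$.

\medskip
\textbf{First case: $L_j\geq L_*$.} The sum over $p$ is $O(1)$, since $mn'-1$ has
$O(1)$ prime factors above $x^\eps$. By Lemma \ref{lem:sector}, a class modulo
$s$ contains $O(Y+L_j/s)$ points of $S_j$. So we may take
$G_j\ll(H+L_j)(Y+L_j/s)$. By \eqref{eq:skew} these $j$ contribute to $V$ at most
\[
 \ll H\Big(\frac{HY}{L_*^2}+\frac H{sL_*}+\frac Y{L_*}+\frac\LL s\Big)
 \ll hP^{2/5}\leq hYP^{-11/10}.
\]

\textbf{Second case: $L_j<L_*$.} Write $g=g_j$. Both $L_j$ and $H/L_j$ exceed $s$.
So every point of $S_j$ has the form $g(b+su)$, with $b\in[0,s)^2\cap\Z^2$ and $u$
in
\[
 \Omega=\{u\in\Z^2:\ |u_1|\leq5L_j/s,\ |u_2|\leq17H/(sL_j)\}.
\]
We have $\#\Omega\ll Y$. The largest number $\rho$ of points of $\Omega$ in one
class modulo a prime $p\in\PP$ satisfies
\[
 \rho\ll1+L_j/(sP)+Y/P^2\ll YP^{-6/5}.
\]
For $w=(b,b')\in\Z^4$, let $X_p(w)$ be the $\Omega\times\Omega$ matrix whose entry
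at $(u,u')$ is
\[
 \Delta_p(mn')\Delta_p(m'n),\qquad(m,n)=g(b+su),\quad(m',n')=g(b'+su').
\]
Put $X=\sum_{p\in\PP}X_p$. Let $w(r)\in[0,s)^4$ be the reduction modulo $s$ of
$(g^{-1}(r_1,r_2),\,g^{-1}(\overline{r_2},\overline{r_1}))$. Then we may take
\begin{equation}\label{eq:Gj}
 G_j=\#\Omega\sum_r\|X(w(r))\| .
\end{equation}

We first estimate $X(w)$ when $w$ is uniformly random modulo $\prod_{p\in\PP}p$.
The matrices $X_p$ are then independent. Since
$\sum_{n\bmod p}|\Delta_p(mn)|\leq2$ for every $m$, the absolute row and column
sums of $X_p$ are at most $4\rho$. Thus $\|X_p\|\leq4\rho$. For each entry the
vector $(m,n,m',n')$ is uniform modulo $p$. So the entry has mean $p^{-4}$, and its
absolute value has mean at most $4p^{-2}$. Taking row sums again, we find
\[
 \|\E X_p\|\leq\#\Omega\,p^{-4},\qquad
 \|\E X_pX_p^{\mathsf T}\|,\ \|\E X_p^{\mathsf T}X_p\|\leq16\rho\,\#\Omega\,p^{-2}.
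\]

The matrix Bernstein inequality \cite[Theorem 1.6]{Tropp} concerns independent real
$d\times d$ matrices $Z_p$ of mean zero with $\|Z_p\|\leq\kappa$. If both
$\|\sum\E Z_pZ_p^{\mathsf T}\|$ and $\|\sum\E Z_p^{\mathsf T}Z_p\|$ are at most
$\sigma^2$, it states that
\[
 \mathbb P\Big(\Big\|\sum Z_p\Big\|\geq t\Big)
 \leq2d\exp\Big(-\frac{t^2/2}{\sigma^2+\kappa t/3}\Big)\qquad(t\geq0).
\]
We take $Z_p=X_p-\E X_p$. Centering decreases the second moments in the positive
semidefinite order, so $\sigma$ and $\kappa$ may be taken to be $O(YP^{-11/10})$.
Integrating the tail gives $\E\|X\|^{100}\ll(YP^{-11/10}\LL)^{100}$, and hence
\begin{equation}\label{eq:trace}
 \E\operatorname{tr}\big((XX^{\mathsf T})^{50}\big)\ll Y(YP^{-11/10}\LL)^{100}.
\end{equation}

We now transfer this bound to the points $w(r)$. Let $q\leq s$ be coprime to $s$.
We claim that the proportion of $r$ for which $w(r)$ lies in a given class modulo
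$q$ is
\begin{equation}\label{eq:equi}
 q^{-4}+O(s^{-1/2+o(1)}).
\end{equation}
Inside $[0,s)^4$, viewed as $(\Z/s\Z)^4$, this class is a product of four
progressions with difference $q$. The normalized Fourier coefficient of its
indicator is $q^{-4}+O(1/s)$ at $0$. At $\xi$ it is
$O(\prod_i(1+|\xi_i'|)^{-1})$, where $\xi_i'$ is the absolutely least residue of
$q\xi_i$ modulo $s$. So the coefficients at the nonzero $\xi$ with $\gcd(\xi,s)=d$
have absolute sum $O(\LL^4/d)$. For such $\xi$, the sum
$\sum_r\e(\xi\cdot w(r)/s)$ is a product of two Kloosterman sums
$S(a_1,a_2;s)S(a_3,a_4;s)$ with $\gcd(a_1,\dots,a_4,s)=d$. Weil's bound is
$|S(a,a';s)|\leq\tau(s)s^{1/2}\gcd(a,a',s)^{1/2}$. The two greatest common divisors
have product at most $ds$, so the sum is at most $\tau(s)^2s^{3/2}d^{1/2}$.
Summing over $d\mid s$ and dividing by $\ph(s)^2$ proves \eqref{eq:equi}.

The trace in \eqref{eq:trace} is a sum of $(\#\Omega\,\#\PP)^{100}\ll P^{400}$
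products of entries of the $X_p$. Each is bounded by $1$ and depends on $w$ only
modulo some $q\leq(2P)^{100}$ coprime to $s$. By \eqref{eq:equi}, the mean of the
trace over the $w(r)$ differs from its expectation by $O(P^{800}s^{-1/2+o(1)})$.
This is $O(1)$, as $s\geq x^{1/7}$. By H\"older's inequality and $Y\leq P^3$, the
mean of $\|X(w(r))\|$ is therefore $O(YP^{-107/100}\LL)$. Now \eqref{eq:Gj} and
$s^2Y=h$ give $G_j\ll hYP^{-107/100}\LL$. Together with the first case, this proves
\eqref{eq:V}.
\end{proof}

\subsection{Proof of Theorem \ref{th:ec}}
We divide the pairs into boxes $m\sim M'$, $k\sim K'$, where $M'=2^{-i}M\geq1/2$,
$K'=2^{-j}K$ and $i,j\geq1$. The numbers $M'K'$ have sum at most $MK$. We may
discard the boxes with $K'<K(\log K)^{-A}$ in (i), and those with $K'<\delta K$ in
(ii). For a remaining box put
\[
 X=K'M'^2,\qquad h=X^{1/2},\qquad Z=M'^2/h=M'/\sqrt{K'},
\]
so that $X=K'Zh$ and $\log X\asymp\log K$. We apply the previous results with
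$x=X/2,X,2X,4X$. Let $\mathcal E_q(y)=|\psi(y,h;q,1)-h/\ph(q)|$, and let $E_q$ be
its root mean square on $[X/2,8X]$.

The interval $J_{m,k}=[km^2-h,km^2]$ lies in $[X/2,8X]$. For fixed $m$, each $y$
belongs to $O(1+1/Z)$ of these intervals. Suppose that $(m,k)$ is missing and
$y\in J_{m,k}$. By \eqref{eq:ruck}, the interval $(y,y+h]$ contains no prime
congruent to $1$ modulo $m$. It contains $O(\log X)$ higher prime powers, while
$h/m\geq\sqrt{K'}/2$. Therefore
\begin{equation}\label{eq:missing}
 \psi(y,h;m,1)\leq h/(2m)\qquad(y\in J_{m,k}).
\end{equation}

(i) If $B'$ is large enough, then $Z\leq1$ and the moduli $m\sim M'$ are in the
range of Theorem \ref{th:bv}. By \eqref{eq:missing}, a missing pair has
$\int_{J_{m,k}}\mathcal E_m\gg h^2/M'$. So the number of missing pairs in the box
is
\[
 \ll\frac{M'}{h^2}\cdot\frac XZ\sum_{m\sim M'}E_m\ll M'K'(\log K)^{-A}.
\]

(ii) We may assume that $\delta<10^{-8}$. By (i) we may also assume that
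$M'\geq K^{1/2-\delta}$. Then $X^{-\delta}\leq Z\leq X^\delta$ for large $K$.

Consider the primes $X^{60\delta}<p\leq X^{10^{-6}}$. By an upper bound sieve and
Mertens' theorem, there are $O(\delta M')$ integers $m\sim M'$ divisible by none of
them, with an absolute implied constant. Only $O(M'X^{-60\delta})$ are divisible by
the square of one of them. Every other $m$ can be written as $m=ps$ with $p\nmid s$
and $p\sim P$, for one of $O(\log X)$ values $P\in[X^{60\delta},X^{10^{-6}}]$. Let
$R_P$ count the missing pairs of this form in the box. It suffices to show that
$R_P\ll M'K'(\log X)^{-2}$.

We have $s\asymp M'/P$ and $Y=h/s^2\asymp P^2/Z$. Thus Lemma \ref{lem:remove}
applies, and $s\leq h^{1/2}P^{-3/4}$ is in the range of Theorem \ref{th:bv}. Put
\[
 F_{p,s}(y)=|\psi(y,h;ps,1)-\psi(y,h;s,1)/p| .
\]
If $(ps,k)$ is missing, then \eqref{eq:missing} gives
$F_{p,s}+\mathcal E_s/p\geq h/(2ps)$ on $J_{ps,k}$. Let $\nu_s(y)$ be the number of
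pairs $(p,k)$ under consideration with $y\in J_{ps,k}$. Then
\begin{equation}\label{eq:RP}
 R_P\,\frac{h^2}{M'}\ll\sum_{s,p,k}\int_{J_{ps,k}}F_{p,s}(y)\,dy
 +\frac1P\sum_s\int\nu_s(y)\mathcal E_s(y)\,dy .
\end{equation}
By Lemma \ref{lem:remove} the first term is
\[
 \ll(1+1/Z)\,XhP^{-1/30}=K'h^2(1+Z)P^{-1/30}\ll K'h^2X^{-\delta}.
\]

For the second term, note that $\int\nu_s^2$ is at most $h$ times the number of
solutions of $|kp^2-k'p'^2|\leq Y$. There are $O(PK'(1+1/Z))$ solutions with
$p=p'$. If $p\neq p'$, each of the $O(Y)$ values of the difference determines $k$
modulo $p'^2$, so these solutions number $O(P^2\cdot Y\cdot K'/P^2)$. As
$P\geq1+Z$, we obtain $\int\nu_s^2\ll hK'P^2/Z$. By the Cauchy--Schwarz inequality
and Theorem \ref{th:bv}, the second term of \eqref{eq:RP} is
\[
 \ll\frac1P\Big(\frac{hK'P^2}Z\cdot X\Big)^{1/2}\sum_sE_s
 =K'h\sum_sE_s\ll K'h^2(\log X)^{-2}.
\]
This gives the required bound for $R_P$. \qed

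\end{document}
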